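# Harnack's inequality and weak solvability of SDEs with a large drift in $L^\infty_tL^d_x$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $d\ge3$. We prove the parabolic Harnack inequality, Hölder estimates and Gaussian displacement bounds for $\partial_t-\operatorname{div}(a\nabla)-b\cdot\nabla$, with constants that depend on $b$ only through its $L^\infty_tL^d_x$ norm. No smallness, continuity in time or condition on $\operatorname{div}b$ is assumed. We also settle the weak solvability problem for $dX=b\,dt+\sqrt2\,dW$ at this endpoint, which was left open by Röckner and Zhao. Uniqueness in law always holds among solutions satisfying Krylov's estimates, while existence and unconditional uniqueness in law can both fail.

## 1. Introduction

Throughout, $d\ge3$. We study

$$\partial_tu=\operatorname{div}(a\nabla u)+b\cdot\nabla u \tag{1}$$

and

$$dX_t=b(t,X_t)\,dt+\sqrt2\,dW_t,\qquad X_0=x. \tag{2}$$

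The scale-invariant Lebesgue classes for $b$ are $L^q_tL^p_x$ with $d/p+2/q=1$. Our subject is the endpoint $(p,q)=(d,\infty)$. There, restricting $b$ to a small cylinder need not make its norm small.

### Previous results

Harnack's inequality for (1) is due to Moser [M] for $b=0$ and to Aronson and Serrin [AS] for $d/p+2/q<1$. Nazarov and Ural'tseva [NU, Theorem 3.7′] proved it on the critical line for $p>d$, with a constant depending only on the norm of $b$. At $p=d$ they require a small norm or a sign condition on $\operatorname{div}b$. For divergence-free drifts see also [SSSZ]. Large drifts without structure have been treated, in nondivergence form, when $|b(t,x)|\le\mathfrak b(x)$ for one fixed $\mathfrak b\in L^d$. This is the work of Safonov [S], Chen [C] and Krylov [K1].

For (2), Röckner and Zhao [RZ] proved weak existence and conditional uniqueness on the critical line for $d<p<\infty$. At $p=d$ they assume smallness, continuity in time, or integrability of $\operatorname{div}b$. They write that they "have no answer to the full borderline case without an additional assumption on $b$". The later theories of Morrey and form-bounded drifts also require smallness; see [K2, LZ].

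Luo and Zhao [LZ] recently constructed a divergence-free $b\in L^\infty_tL^d_x$ with no *strong* solution from the origin. In their example a weak solution exists and is unique in law. The known failures of weak existence or uniqueness involve drifts outside $L^\infty_tL^d_x$, such as $-\lambda x/|x|^2$ [BFGM] or supercritical drifts [BG, LR].

### New results

For $1\le\kappa<\infty$ put

$$\|f\|_{d,\kappa}^\kappa=\sum_{j\in\mathbb Z}\Big(2^j\,\big|\{2^j<|f|\le2^{j+1}\}\big|^{1/d}\Big)^\kappa .$$

This is equivalent to the norm of the Lorentz space $L^{d,\kappa}(\mathbb R^d)$, and $L^{d,d}=L^d$. Our hypothesis is

$$a=a^T,\qquad \nu I\le a\le\nu^{-1}I,\qquad \operatorname*{ess\,sup}_t\|b(t,\cdot)\|_{d,\kappa}\le K, \tag{H}$$

where $K$ is any finite number. Unless otherwise stated, the positive constants $C,c,\alpha$ depend only on $d,\nu,\kappa,K$. Write $Q_r(t,x)=(t-r^2,t]\times B_r(x)$.

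**Theorem 1.** *Let $a,b$ be bounded and measurable and satisfy (H). Every nonnegative weak solution of (1) in $(0,4R^2)\times B_{2R}$ satisfies*

$$\sup_{(R^2,2R^2)\times B_R}u\le C\inf_{(3R^2,4R^2)\times B_R}u .$$

*Every weak solution in $Q_R(z)$ satisfies*

$$\operatorname*{osc}_{Q_r(z)}u\le C(r/R)^\alpha\operatorname*{osc}_{Q_R(z)}u\qquad(0<r\le R).$$

The constants do not depend on $\sup|b|$, so the estimates pass to limits of solutions with regularized drifts. This a priori form is necessary: Section 6.4 shows that Harnack's inequality can fail for other bounded weak solutions when $b\in L^\infty_tL^d_x$ is unbounded.

The range $\kappa<\infty$ is sharp. The drifts $-(d+2)x/(|x|^2+\varepsilon^2)$ are bounded in $L^{d,\infty}$. With $a=I$ they admit the solutions $(|x|^2+\varepsilon^2)^2+4d\varepsilon^2t$, which obey no uniform Harnack inequality.

For a path $X$ let $D_{s,h}=\sup_{s\le t\le s+h}|X_t-X_s|$.

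**Theorem 2.** *Let $a,b$ satisfy (H) and be smooth and bounded, with bounded derivatives. The diffusion with generator $\operatorname{div}(a\nabla)+b\cdot\nabla$ satisfies*

$$P_{s,x}\big(D_{s,h}\ge R\big)\le Ce^{-cR^2/h}\qquad\text{for all } s,x\text{ and } h,R>0 .$$

As usual, a weak solution of (2) on $[0,T]$ must satisfy $\int_0^T|b(t,X_t)|\,dt<\infty$ almost surely. We say that it *satisfies Krylov's estimates* if

$$E\int_0^T|f(t,X_t)|\,dt\le C_{p,q,X}\|f\|_{L^q_tL^p_x}\quad\text{whenever }1<p,q<\infty,\ \ \tfrac dp+\tfrac2q<2 .$$

This class contains the uniqueness class of [RZ].

**Theorem 3.**

(a) *For every $b\in L^\infty(0,T;L^d)$ and every $x$, all weak solutions of (2) that satisfy Krylov's estimates have the same law.*

(b) *There is a compactly supported $b\in L^\infty(0,1;L^d)$ such that (2) has no weak solution on $[0,T]$, for any $x\in\mathbb R^d$ and any $T\in(0,1]$.*

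(c) *For each $q\in[1,2)$ there is a compactly supported $b\in L^\infty(0,2;L^d)\cap L^q(0,2;L^\infty)$ such that, for every $x\in\mathbb R^d$, (2) has two weak solutions on $[0,2]$ with different laws.*

### The method

We start from the key idea of Krylov [K1], which he credits to Safonov [S]. If $\mathfrak b\in L^d$, then among many concentric annuli most carry a small $L^d$ norm. Each such annulus delays the process with a fixed probability, so a fast crossing of all of them is unlikely.

For $b\in L^\infty_tL^d_x$ no annulus need be good, because the drift can move with the particle. We therefore apply the pigeonhole principle first to the dyadic levels of $|b(t,\cdot)|$, and then to annuli of many different widths along the path itself. It shows that every sufficiently regular path that travels far meets a point where the process is delayed (Lemma 4). The required regularity follows from the displacement bound with a worse constant. The argument then halves that constant.

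## 2. Splitting the drift

In Sections 2–4 the coefficients are as in Theorem 2. For a bounded Borel field $g$, let $P^g_{s,x}$ be the law of the diffusion with generator $\operatorname{div}(a\nabla)+g\cdot\nabla$. These laws are related by Girsanov's theorem. Parabolic scaling preserves (H), up to a fixed factor in $K$.

**Lemma 1.** *If an event $A$ is determined by the path on $[s,t]$ and $P^{g'}_{s,x}(A)>0$, then*

$$P^g_{s,x}(A)\ge\exp\Big(-\frac{1+H}{P^{g'}_{s,x}(A)}\Big),\qquad H=\frac1{4\nu}E^{g'}_{s,x}\int_s^t|g-g'|^2(r,X_r)\,dr .$$

*Proof.* By Girsanov's theorem, the relative entropy of $P'=P^{g'}_{s,x}$ with respect to $P=P^g_{s,x}$ on $[s,t]$ is at most $H$. Restricting to the partition $\{A,A^c\}$ gives $H\ge P'(A)\log(1/P(A))-\log2$. ∎

In Sections 2–5 we fix $p=5/4$, so that $1<p<d/2$. Put $\Gamma_h(x)=h^{-d/2}e^{-|x|/\sqrt h}$. The next lemma is Moser's iteration with Davies' exponential weight.

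**Lemma 2.** *Suppose $\|g(t,\cdot)\phi\|_2\le\frac\nu{10}\|\nabla\phi\|_2$ for all $t$ and all $\phi\in H^1$. Then for Borel $f\ge0$,*

$$E^g_{s,x}f(X_{s+h})\le C\big(\Gamma_h*f^p(x)\big)^{1/p},\qquad P^g_{s,x}(D_{s,h}\ge R)\le Ce^{-R/(4\sqrt h)} .$$

*Proof.* By scaling take $h=1$. Mollification preserves the assumption, so we may take $g$ smooth and $f\in C_c^\infty$. After reversing time, the expectation equals $u(1,x)$, where $u$ solves (1) with drift $g$ and $u(0)=f$.

Put $\psi(y)=-|y-x|/p$ and $v=e^\psi u$. For $r\ge p$ put $w=v^{r/2}$. Integration by parts gives

$$\begin{aligned}\frac d{dt}\int w^2={}&-\frac{4(r-1)}r\int a\nabla w\cdot\nabla w+2(r-2)\int w\,a\nabla w\cdot\nabla\psi+r\int w^2a\nabla\psi\cdot\nabla\psi\\&+2\int w\,g\cdot\nabla w-r\int w^2g\cdot\nabla\psi .\end{aligned}$$

Since $4(r-1)/r\ge4/5$ and $|\nabla\psi|\le1$, the assumption and Young's inequality give

$$\frac d{dt}\|w\|_2^2+\frac\nu2\|\nabla w\|_2^2\le Cr^2\|w\|_2^2 .$$

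Taking $r=p$ yields $\sup_{t\le1}\|v(t)\|_p\le C\|v(0)\|_p$.

Let $\chi=1+2/d$. A cutoff in time and the parabolic Sobolev inequality give, for $0\le\tau<\tau'\le1/2$,

$$\|v\|_{L^{\chi r}((\tau',1)\times\mathbb R^d)}\le\Big(\frac{Cr^2}{\tau'-\tau}\Big)^{1/r}\|v\|_{L^r((\tau,1)\times\mathbb R^d)} .$$

Iterating with $r=p\chi^k$ and $\tau=(1-2^{-k})/2$ gives $u(1,x)=v(1,x)\le C\|v(0)\|_p$. This is the first estimate.

It implies $P^g_{s,x}(|X_t-x|\ge R/2)\le Ce^{-R/(4\sqrt h)}$ for all $s,x$ and $s<t\le s+h$. If $D_{s,h}\ge R$, then $X_{s+h}$ is at distance at least $R/2$ either from $x$ or from the point of first exit from $B_R(x)$. The strong Markov property gives the second estimate. ∎

For $\varepsilon>0$ define

$$A_j(t)=\{2^j<|b(t,\cdot)|\le2^{j+1}\},\qquad J(t)=\{j:\ 2^j|A_j(t)|^{1/d}>\varepsilon\},$$

$$b_2=\sum_{j\in J(t)}b\,1_{A_j(t)},\qquad b_1=b-b_2 .$$

Then $|\{|b_1(t,\cdot)|>\lambda\}|\le C(\varepsilon/\lambda)^d$ for all $\lambda>0$. Rearrangement and Hardy's inequality give $\|b_1\phi\|_2\le C\varepsilon\|\nabla\phi\|_2$. Fix $\varepsilon=\varepsilon(d,\nu)$ so that Lemma 2 applies to $b_1$. By (H),

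$$\#J(t)\le(K/\varepsilon)^\kappa,\qquad|A_j(t)|\le K^d2^{-jd},\qquad\|b_2(t,\cdot)\|_d\le C. \tag{3}$$

Define

$$F(s,h,x)=\big(\Gamma_h*|b_2(s,\cdot)|^{2p}(x)\big)^{1/p},\qquad V(t,x)=\int_0^1F(t+h,h,x)\,dh .$$

Writing $V(t,x)=\int_t^{t+1}F(s,s-t,x)\,ds$ and using Fatou's lemma, we see that $V$ is lower semicontinuous.

By Lemma 2, $E^{b_1}_{t,x}\int_t^{t+1}|b_2(r,X_r)|^2\,dr\le CV(t,x)$. Hence, by Lemma 1, for events $A$ determined by the path on $[t,t+1]$,

$$P^{b_1}_{t,x}(A)\ge\tfrac12\quad\Longrightarrow\quad P^b_{t,x}(A)\ge e^{-C(1+V(t,x))}. \tag{4}$$

**Lemma 3.** *Let $\Phi(s,h)=\sup_xF(s,h,x)$. The following hold for every $s$.*

(i) $\int_0^\infty\Phi(s,h)\,dh\le C$.

(ii) $F(s,h',x)\le CF(s,h,x)$ *for $h/2\le h'\le h$.*

(iii) *Let $h\le1\le\ell$ and let $S\subset\mathbb N$ be finite. If $(i-1)\ell\le|x_i-x_0|\le i\ell$ for $i\in S$, then*

$$\sum_{i\in S}F(s,h,x_i)\le Ch^{-1}(\#S)^{1-2/d}.$$

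*Proof.* By (3),

$$\Phi(s,h)\le C\sum_{j\in J(s)}4^j\min\big(1,(4^jh)^{-d/(2p)}\big).$$

Since $d>2p$, every term has the same finite integral in $h$. The number of terms is bounded, which proves (i).

Part (ii) follows from $\Gamma_{h'}\le2^{d/2}\Gamma_h$.

For (iii), Jensen's inequality gives $F^{d/2}\le C\,\Gamma_h*|b_2|^d$. Also $\sum_i\Gamma_h(x_i-y)\le Ch^{-d/2}$ for all $y$. So $\sum_iF(s,h,x_i)^{d/2}\le Ch^{-d/2}$ by (3), and Hölder's inequality finishes the proof. ∎

## 3. The pigeonhole principle along a path

**Lemma 4.** *There is $C_0=C_0(d,\nu,\kappa,K)$ with the following property. Let $N\ge1$ be an integer, let $L\ge2^N$, and let $0<t_1-t_0\le1$. Let $\gamma:[t_0,t_1]\to\mathbb R^d$ be continuous, with $|\gamma(t_1)-\gamma(t_0)|\ge L$ and*

$$|\gamma(t)-\gamma(t')|<2^{-N}L\qquad\text{whenever }|t-t'|\le8^{-N}. \tag{5}$$

*Then $V(t,\gamma(t))\le C_0$ for some $t\in(t_0,t_1)$.*

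It is essential that $C_0$ does not depend on $N$ or $L$.

*Proof.* **Crossing intervals.** Put $\varrho(t)=|\gamma(t)-\gamma(t_0)|/L$. For $0\le n\le N$ and $1\le i\le2^n$ we construct closed intervals $I_{n,i}$ on which $\varrho$ runs from $(i-1)2^{-n}$ to $i2^{-n}$ and stays between these values.

The interval $I_{0,1}$ starts at $t_0$ and ends when $\varrho$ first equals $1$. Given $I_{n,i}$, let $I_{n+1,2i-1}$ be its part before the first visit of $\varrho$ to the middle value. Let $I_{n+1,2i}$ be its part after the last such visit.

For fixed $n$ the interiors are disjoint. By (5), $|I_{n,i}|>8^{-N}$. Let $\mu$ be the probability measure with mass $2^{-N}$ at the midpoint of each $I_{N,i}$. The interior of $I_{n,i}$ then has $\mu$-measure $2^{-n}$.

**Short times.** By Fubini's theorem and Lemma 3(i), every interval $I$ satisfies

$$\int_I\int_0^{|I|}\Phi(t+h,h)\,dh\,dt\le C|I| .$$

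So we can choose $t_{n,i}$ in the interior of $I_{n,i}$ such that, with $x_{n,i}=\gamma(t_{n,i})$,

$$V(t_{n,i},x_{n,i})\le C+R_{n,i},\qquad R_{n,i}=\int_{|I_{n,i}|}^1F(t_{n,i}+h,h,x_{n,i})\,dh .$$

**Long times.** For $0\le k<3N$ and $s\in\mathbb R$ let

$$S_n(k,s)=\{i:\ |I_{n,i}|\le2^{-k},\ \ s-2^{-k}\le t_{n,i}\le s\}.$$

Split the range of $h$ dyadically. Lemma 3(ii), followed by Lemma 3(iii) with $\ell=2^{-n}L\ge1$, gives

$$\sum_iR_{n,i}\le C\sum_{k=0}^{3N-1}\int_{\mathbb R}\sum_{i\in S_n(k,s)}F(s,2^{-k},x_{n,i})\,ds\le C\sum_{k=0}^{3N-1}2^k\int_{\mathbb R}\big(\#S_n(k,s)\big)^{1-2/d}\,ds .$$

Let $m=m(k,s)$ be the $\mu$-measure of $[s-2^{1-k},s+2^{-k}]$. This interval contains $I_{n,i}$ for every $i\in S_n(k,s)$. Hence $\#S_n(k,s)\le2^nm$, and in particular $S_n(k,s)$ is empty unless $2^nm\ge1$. Therefore

$$\sum_{n=1}^N2^{-n}\big(\#S_n(k,s)\big)^{1-2/d}\le m\sum_{n:\,2^nm\ge1}(2^nm)^{-2/d}\le Cm .$$

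Since $\int m(k,s)\,ds=3\cdot2^{-k}$, we obtain

$$\frac1N\sum_{n=1}^N2^{-n}\sum_{i=1}^{2^n}R_{n,i}\le\frac CN\sum_{k=0}^{3N-1}2^k\cdot3\cdot2^{-k}=9C .$$

The left side is an average of the numbers $R_{n,i}$. So one of them is at most $9C$, which proves the lemma. ∎

## 4. Proof of Theorem 2

Write $P=P^b$. Call $\Lambda>0$ *admissible* if

$$P_{s,x}(D_{s,h}\ge\Lambda\sqrt h)\le\tfrac12\qquad\text{for all }s,x\text{ and }0<h\le1 .$$

Some $\Lambda$ is admissible, because the Itô coefficients are bounded. For admissible $\Lambda$, the strong Markov property gives

$$P_{s,x}(D_{s,h}\ge k\Lambda\sqrt h)\le2^{-k}\qquad(k\in\mathbb N,\ h\le1). \tag{6}$$

**Claim.** *There is $\Lambda_0=\Lambda_0(d,\nu,\kappa,K)$ such that if $\Lambda\ge\Lambda_0$ is admissible, then so is $\Lambda/2$.*

Rescaling a time interval of length $h\le1$ to unit length keeps $\Lambda$ admissible. So it suffices to prove $P_{0,x}(D_{0,1}\ge\Lambda/2)\le1/2$.

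By Lemma 2, choose $R_0$ such that $P^{b_1}_{t,y}(D_{t,1}<R_0)\ge1/2$ for all $t,y$. By (4), there is $c_0\in(0,1)$ such that

$$P_{t,y}(D_{t,1}<R_0)\ge c_0\quad\text{on the closed set }G=\{V\le C_0\}. \tag{7}$$

Choose integers $M$ and then $N$ so that

$$(1-c_0)^M\le\tfrac14,\qquad 8^N\,2^{-\lfloor2^{N/2}/(12M)\rfloor}\le\tfrac14 .$$

These numbers do not depend on $\Lambda$. Put $\Lambda_0=4M(2^N+R_0)$ and $L=\Lambda/(4M)$. Then $L\ge2^N$ and $L>R_0$.

Let $\Omega_0$ be the event that $X$ satisfies (5) on $[0,1]$, and put $h=2\cdot8^{-N}$. Outside $\Omega_0$ there is an integer $0\le i<8^N$ with

$$D_{i8^{-N},h}\ge2^{-N-1}L\ge\frac{2^{N/2}}{12M}\,\Lambda\sqrt h .$$

By (6) and the choice of $N$, $P_{0,x}(\Omega_0^c)\le1/4$.

Define stopping times by $\theta_0=0$ and

$$\sigma_j=\inf\{t\ge\theta_{j-1}:(t,X_t)\in G\},\qquad\theta_j=\inf\{t\ge\sigma_j:|X_t-X_{\sigma_j}|\ge R_0\}.$$

By (7) and the strong Markov property, $P_{0,x}(\theta_M\le1)\le(1-c_0)^M\le1/4$.

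On $\Omega_0$ we have $|X_t-X_{\theta_{j-1}}|<L$ for $\theta_{j-1}\le t\le\sigma_j\wedge1$. Otherwise Lemma 4 would give a visit to $G$ strictly between $\theta_{j-1}$ and $\sigma_j$. On $[\sigma_j,\theta_j]$ the displacement is at most $R_0$. So on $\Omega_0\cap\{\theta_M>1\}$,

$$D_{0,1}\le M(L+R_0)<\Lambda/2 .$$

This event has probability at least $1/2$, which proves the Claim.

Repeated halving shows that $\Lambda_0$ is admissible. By scaling, the restriction $h\le1$ can now be dropped.

We finish as in [K1]. Let $\tau_R$ be the time needed to exit the ball of radius $R$ about the starting point. For $\lambda>0$ and $\rho=\Lambda_0/\sqrt\lambda$,

$$E_{s,x}e^{-\lambda\tau_\rho}\le\tfrac12+\tfrac1{2e}<1 .$$

The strong Markov property gives $E_{s,x}e^{-\lambda\tau_R}\le Ce^{-cR\sqrt\lambda}$. Hence $P_{s,x}(\tau_R\le h)\le Ce^{\lambda h-cR\sqrt\lambda}$. Take $\sqrt\lambda=cR/(2h)$. ∎

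## 5. Proof of Theorem 1

First let the coefficients be as in Theorem 2. We use Aronson's lower bound for the killed kernel without drift [FS, Lemma 5.1], in the following form. If $y\in B_{5/4}$, $A\subset B_1$ and $\eta/2\le t-s\le1$, then

$$P^0_{s,y}\big(X_t\in A,\ X_{[s,t]}\subset B_2\big)\ge c(d,\nu,\eta)\,|A| . \tag{8}$$

**Lemma 5.** *For each $\eta\in(0,1)$ there is $c_\eta=c(d,\nu,\kappa,K,\eta)>0$ such that*

$$P^b_{s,x}\big(X_t\in A,\ X_{[s,t]}\subset B_2\big)\ge c_\eta$$

*whenever $x\in B_1$, $\eta\le t-s\le1$, $A\subset B_1$ and $|A|\ge\eta$.*

*Proof.* Constants in this proof may depend on $\eta$. By Theorem 2 and Lemma 2, fix $\delta\le\eta/4$ so that $\{D_{r,\delta}\ge1/8\}$ has probability at most $1/4$ under every $P^b_{r,y}$ and every $P^{b_1}_{r,y}$.

*Step 1.* Lemma 3(i) gives $\int_s^{s+\delta}\sup_yV(r,y)\,dr\le C$. Choose $s_1\in[s,s+\delta]$ with $\sup_yV(s_1,y)\le C/\delta$. With $P^b_{s,x}$-probability at least $3/4$, the path moves less than $1/8$ on $[s,s_1]$.

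*Step 2.* Put $s_2=s_1+\delta$ and

$$U(y)=E^0_{s_2,y}\int_{s_2}^t|b(r,X_r)|^2\,dr .$$

Lebesgue measure is invariant under $P^0$. By (3) and $d\ge3$, $\int|b|^21_{\{|b|>1\}}\,dx\le C$ at each time. Hence $\int_{B_2}U\le C$, and the set $Z=\{y\in B_2:U(y)>\lambda\}$ has measure at most $C/\lambda$.

By Lemma 2, fix $\lambda$ so large that $P^{b_1}_{s_1,y}(X_{s_2}\in Z)\le1/4$ for all $y$. Then (4) gives

$$P^b_{s_1,y}\big(D_{s_1,\delta}<1/8,\ X_{s_2}\notin Z\big)\ge c\qquad\text{for all }y .$$

*Step 3.* For $y\in B_{5/4}\setminus Z$, Lemma 1 with $g'=0$ and (8) give

$$P^b_{s_2,y}\big(X_t\in A,\ X_{[s_2,t]}\subset B_2\big)\ge c .$$

The Markov property combines the three steps. ∎

Reversing time, rescaling and applying Itô's formula turn Lemma 5 into a growth property.

**(G)** *Let $u\ge0$ solve (1) in $[s,t]\times B_{2r}(y)$, with $\eta r^2\le t-s\le r^2$. If $|\{u(s,\cdot)\ge\lambda\}\cap B_r(y)|\ge\eta r^d$, then $u(t,\cdot)\ge c_\eta\lambda$ on $B_r(y)$.*

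The rest follows the classical scheme of Krylov and Safonov.

**Hölder estimate.** Let $z=(t,x)$ and $Q=Q_{2r}(z)$. At time $t-r^2$, one of the functions $u-\inf_Qu$ and $\sup_Qu-u$ is at least $\frac12\operatorname{osc}_Qu$ on half of $B_r(x)$. By (G),

$$\operatorname*{osc}_{Q_{r/2}(z)}u\le(1-c)\operatorname*{osc}_{Q_{2r}(z)}u .$$

Iteration proves the Hölder estimate, with some $\alpha\in(0,1)$.

**Harnack's inequality.** Take $R=1$. Fix $z_0\in(1,2)\times B_1$ and $z_1=(t_1,x_1)\in(3,4)\times B_1$. There is $\beta=\beta(d,\nu,\kappa,K)>0$ such that, for $(t,y)\in\overline Q_{1/4}(z_0)$ and $\rho\le1/8$,

$$u(z_1)\ge c\rho^\beta\inf_{B_\rho(y)}u(t,\cdot). \tag{9}$$

To see this, apply (G) with $r=2\rho,4\rho,\dots$ and time steps $r^2$, until $r\in(1/8,1/4]$. This takes at most $\log_2(1/\rho)$ steps and time at most $1/12$. Then apply (G) with $r=1/8$ in 256 equal time steps ending at $t_1$, moving the centre uniformly from $y$ to $x_1$. Each step loses a fixed factor, which gives (9).

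Assume $u(z_0)>0$. Let $r_*\in[0,1/4)$ maximize

$$(1/4-r)^\beta\max_{\overline Q_r(z_0)}u ,$$

where $\overline Q_0(z_0)=\{z_0\}$. Let $m=u(z_*)$ be the maximum of $u$ on $\overline Q_{r_*}(z_0)$, and put $\rho=(1/4-r_*)/2$. Maximality gives

$$u(z_0)\le(8\rho)^\beta m,\qquad u\le2^\beta m\ \text{ on }Q_\rho(z_*).$$

By the Hölder estimate, $u\ge m/2$ on $Q_{c\rho}(z_*)$. Then (9) gives $u(z_1)\ge c\rho^\beta m\ge c\,u(z_0)$.

**Measurable coefficients.** Let $a_n,b_n$ be mollifications of $a,b$. They satisfy (H) with $K$ replaced by $CK$. On a slightly smaller cylinder, let $u_n$ solve the mollified equation with the initial and lateral data of $u$. The maximum principle gives $\inf u\le u_n\le\sup u$.

The difference $u_n-u$ solves the mollified equation with zero data and source

$$\operatorname{div}((a_n-a)\nabla u)+(b_n-b)\cdot\nabla u ,$$

which tends to zero in $L^2_tH^{-1}_x$. Since $\sup|b_n|\le\sup|b|$, the energy estimate gives $u_n\to u$ in $L^2$. Both estimates pass to the limit. ∎

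## 6. Proof of Theorem 3

### 6.1 Conditional uniqueness

Röckner and Zhao [RZ] pass from a Hölder estimate to uniqueness by Nirenberg's interpolation inequality. We follow that route, with Theorems 1 and 2 replacing their divergence condition.

Extend $b$ by zero and let $b_n$ be its mollifications. Fix $t\le T$ and $\phi\in C_c^\infty$. Let $u_n$ solve

$$\partial_su_n+\Delta u_n+b_n\cdot\nabla u_n=0\quad(s<t),\qquad u_n(t)=\phi .$$

Constants below may depend on $\phi$ and $T$, but not on $n$.

Put $r=\sqrt{t-s}$. Theorem 2 gives $|u_n(s,\cdot)-\phi|\le Cr$. So $|u_n(s,x)-u_n(s,y)|\le C\min(1,|x-y|)$ when $|x-y|\ge r$. Also $u_n$ oscillates by at most $Cr$ on $[s,t)\times B_r(x)$, so Theorem 1 bounds the same difference by $Cr(|x-y|/r)^\alpha$ when $|x-y|<r$. Thus $[u_n(s,\cdot)]_{C^\alpha}\le C$ for $0\le s\le t$.

Let $\mathcal M$ be the spatial maximal operator. Comparing $\nabla u_n$ with its mollification at any scale $\rho$ gives

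$$|\nabla u_n|\le C\rho\,\mathcal M|D^2u_n|+C\rho^{\alpha-1}.$$

Optimizing in $\rho$ gives $|\nabla u_n|\le C(\mathcal M|D^2u_n|)^\theta$, where $\theta=\frac{1-\alpha}{2-\alpha}$. With $p_1=\frac d{2-\alpha}$ and $p_2=\frac d{1-\alpha}$, it follows that

$$\|\nabla u_n(s)\|_{p_2}\le C\|D^2u_n(s)\|_{p_1}^\theta,\qquad \frac1{p_1}=\frac1d+\frac1{p_2}.$$

Fix $q>2/\alpha$. Maximal regularity for the heat equation gives

$$\|D^2u_n\|_{L^{2q}L^{p_1}}\le C+C\|b_n\|_{L^\infty L^d}\|\nabla u_n\|_{L^{2q}L^{p_2}}\le C+C\|D^2u_n\|_{L^{2q}L^{p_1}}^\theta .$$

The left side is finite and $\theta<1$. So $\nabla u_n$ is bounded in $L^{2q}L^{p_2}$.

Let $X$ be a solution satisfying Krylov's estimates. Since $d/p_1+2/q<2$,

$$E\int_0^t|(b-b_n)\cdot\nabla u_n|(s,X_s)\,ds\le C_X\|b-b_n\|_{L^{2q}L^d}\longrightarrow0 .$$

Itô's formula now shows that $u_n(s,X_s)\to E[\phi(X_t)\mid\mathcal F_s]$ in $L^1$. The functions $u_n$ do not depend on $X$. Induction on the number of times therefore determines all finite-dimensional distributions of $X$. ∎

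In the two constructions below we use the noise $\sigma\,dW$ with a small fixed $\sigma>0$. Multiplying $X$ by $\sqrt2/\sigma$ converts the equation to (2) and preserves the stated classes of drifts.

### 6.2 Nonexistence

Let $[0,1]$ be the interval of generation $0$. An interval $I$ of generation $k$ has length $r_I^2$, where $r_I=4^{-k}$. Divide it into 16 equal parts. The odd-numbered parts are its *children*, of generation $k+1$. The even-numbered parts are its *gates*. For $t$ inside a gate of $I$ put

$$b(t,x)=-\frac{64}{r_I}\,\frac x{|x|}\,1_{\{|x|<3r_I\}},$$

where $x/|x|$ means $e_1$ at $x=0$. At all other times put $b=0$. Then $b\in L^\infty_tL^d_x$.

Let $N_I$ be the event that $\sigma|W_t-W_s|\le r_I/12$ for all $s,t\in I$. Its probability does not depend on $I$. Fix $\sigma$ so that $P(N_I)\ge0.95$.

Suppose that $X$ is a weak solution on $[0,T]$. Consider intervals $I\subset[0,T]$ of the construction, and write $r=r_I$. Call $I$ *entered* if $|X_{\inf I}|\le r$.

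**Step 1.** *If $I$ is entered and $N_I$ occurs, then its last seven children are entered, and $\int_I|b(t,X_t)|\,dt\ge r$.*

During a child the drift vanishes outside $B_{3r/4}$. So a path that starts the child in $\overline B_r$ ends it in $\overline B_{13r/12}$.

Let $s$ be the start of the following gate. On that gate put $Y_t=X_t-\sigma(W_t-W_s)$, so that $\dot Y_t=b(t,X_t)$ and $|X-Y|\le r/12$. When $r/6\le|Y|\le2r$, we have $|X|<3r$ and the angle between $X$ and $Y$ is at most $\pi/6$. Hence $\frac d{dt}|Y|\le-32/r$ there.

The gate lasts for time $r^2/16$. So $|Y|\le13r/12$ throughout it, and $|Y|\le r/6$ at its end. Thus $|X|\le r/4$ at its end, and the gate contributes $4r$ to the integral. Repeating this for each child and gate proves Step 1.

**Step 2.** *For every $m\ge0$, on the event that $I$ is entered,*

$$P\Big(\int_I|b(t,X_t)|\,dt\ge(5/4)^mr_I\ \Big|\ \mathcal F_{\inf I}\Big)\ge0.9 . \tag{10}$$

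Step 1 gives the case $m=0$. Assume (10) holds for $m$ and all intervals. Say that a child $J$ *fails* if it is entered and $\int_J|b(t,X_t)|\,dt<(5/4)^mr_J$. This event belongs to $\mathcal F_{\sup J}$ and has conditional probability at most $0.1$ given $\mathcal F_{\inf J}$.

So the conditional probability that at least three of the last seven children fail is at most $\binom73 10^{-3}=0.035$. If $I$ is entered, $N_I$ occurs and at most two of them fail, then the integral over $I$ is at least $5(5/4)^mr/4$. Since $0.05+0.035<0.1$, (10) holds for $m+1$.

**Step 3.** Let $m\to\infty$ in (10). The drift is almost surely integrable along a weak solution, so every $I\subset[0,T]$ is entered with probability zero.

Take $I=[0,16^{-k}]\subset[0,T]$. If $|x|\le r$, then $I$ is entered, a contradiction. If $|x|>r$, the following has positive probability: during the first child, $x+\sigma W$ avoids $\overline B_{3r/4}$ and ends in $B_r$; and during the first gate, $\sigma W$ oscillates by at most $r/12$. On this event $X=x+\sigma W$ during the first child. By the argument of Step 1 the second child is entered, again a contradiction. ∎

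### 6.3 Nonuniqueness

We insert a sign at a very small scale and carry it to scale one by repeated majority votes. This is von Neumann's method of computing with unreliable components [vN].

**The construction.** Fix an integer $n\ge12$ with $n^{2-q}>6$, and then $A$ with $2e^{-A/7}\le1/(4n)$. For $j=0,1,2,3$ let

$$Z_j=\{-j,-j+2,\dots,j\}\,e_1 .$$

Let $\pi_j(x)$ be the point of $Z_j$ nearest to $x$, with ties broken to the right. Put

$$v_j(x)=A(\pi_j(x)-x)1_{\{|x|<5\}},\qquad g^\pm(x)=A(\pm e_1-x)1_{\{|x|<5\}} .$$

Divide $[0,1]$ into seven equal parts, called in order gate 0, window 0, gate 1, window 1, gate 2, window 2, gate 3. Inside window $j$ choose disjoint closed intervals $J_{j,z}$ of length $n^{-2}$, one for each $z\in Z_j$. There are six such intervals in all.

Let $g$ be a bounded Borel field on $[0,1]\times\mathbb R^d$ that vanishes for $|x|\ge5$. Define another such field by

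$$\mathcal Tg(t,x)=\begin{cases}v_j(x),&t\text{ in gate }j,\\ n\,g\big(n^2(t-\inf J_{j,z}),\,n(x-z)\big),&t\in J_{j,z},\\0,&\text{otherwise.}\end{cases}$$

The rescaling in the second line preserves both the $L^d$ norm and the noise level $\sigma$.

Say that $g$ *votes $\pm$* if the solution with drift $g$ satisfies $P(\pm X_1\cdot e_1\ge1/2)\ge0.9$ from every starting point in $\overline B_1$.

**Lemma 6.** *For small $\sigma$, independent of $g$, the field $g^\pm$ votes $\pm$, and $\mathcal Tg$ votes $\pm$ whenever $g$ does.*

*Proof.* For small $\sigma$, each of the following holds with probability at least $0.99$, uniformly in the starting point $x$.

1. The field $g^\pm$ takes $x\in\overline B_1$ into $B_{1/2}(\pm e_1)$ in time one.
2. Gate 0 takes $x\in\overline B_1$ into $B_{1/(2n)}(0)$.
3. For $j\ge1$ and $z\in Z_{j-1}$, gate $j$ takes $x\in B_{6/n}(z)$ into one of the two balls $B_{1/(2n)}(z\pm e_1)$. If $|(x-z)\cdot e_1|\ge1/(4n)$, the sign is that of $(x-z)\cdot e_1$.
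4. During a given window, $\sigma W$ oscillates by at most $1/(4n)$.

Items 1 and 2 follow by comparison with the linear ODE, and item 4 is clear.

For item 3, put $Y=X-z$. While $|Y|<2$, its drift is $A(\operatorname{sgn}(Y^1)e_1-Y)$. By Tanaka's formula, $\hat Y=(|Y^1|,Y^2,\dots,Y^d)$ solves

$$d\hat Y=A(e_1-\hat Y)\,dt+\sigma\,d\hat W$$

with reflection at $\{y^1=0\}$, where $\hat W$ is a Brownian motion. The Skorokhod reflection map is Lipschitz. So by Gronwall's lemma, $\hat Y_t$ stays within $C_A\sigma\sup|\hat W|$ of the path $e_1+e^{-At}(\hat Y_0-e_1)$. This path stays in $\overline B_1$, has increasing first coordinate, and ends within $1/(4n)$ of $e_1$. Item 3 follows.

Now let $g$ vote $+$; the other sign is treated in the same way. Suppose that the solution with drift $\mathcal Tg$ starts window $j$ in $B_{1/(2n)}(z)$, where $z\in Z_j$. Under item 4 it starts $J_{j,z}$ in $B_{1/n}(z)$. It also stays in $B_{6/n}(z)$ during the window, and feels no drift there outside $J_{j,z}$.

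Say that the window *errs* if the solution starts $J_{j,z}$ in $B_{1/n}(z)$ and ends it with $(X-z)\cdot e_1<1/(2n)$. By scaling, this has conditional probability at most $0.1$ given the past at the start of the window. If the window does not err, items 4 and 3 put the solution in $B_{1/(2n)}(z+e_1)$ after the next gate. If it errs, they still put it in one of the balls $B_{1/(2n)}(z\pm e_1)$.

The probability that one of the four gates or three windows violates items 2–4 is at most $0.07$. The probability that two or more windows err is at most $0.03$. Outside these events the solution ends within $1/(2n)$ of $e_1$ or $3e_1$. ∎

**The limiting drift.** Put $b_k^\pm=\mathcal T^kg^\pm$. By Lemma 6, $b_k^\pm$ votes $\pm$. These fields are uniformly bounded in $L^\infty_tL^d_x$.

Let $E_k$ be the union of the $6^k$ closed intervals of length $n^{-2k}$ on which $b_k^\pm$ is a rescaled copy of $g^\pm$. These sets decrease. For $t\notin E_k$, the field $b_m^\pm(t,\cdot)$ depends neither on $m\ge k$ nor on the sign. Call it $b(t,\cdot)$, and put $b=0$ on the null set $\bigcap_kE_k$.

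All the fields $b_m^\pm$ and $b$ are dominated by the function $\omega(t)$ equal to $8An^k$ on $E_k\setminus E_{k+1}$. Moreover

$$\int_0^1\omega^q\,dt\le(8A)^q\sum_k(6n^{q-2})^k<\infty .$$

So $b\in L^\infty_tL^d_x\cap L^q_tL^\infty_x$. Now shift the whole construction to the time interval $[1,2]$, and set all drifts to zero on $[0,1)$.

**Two solutions.** Fix $x$ and a sign. Let $(X^k,W^k)$ be a solution from $x$ with drift $b_k^\pm$. Since $\omega\in L^1$, these pairs are tight. By Skorokhod's representation theorem, we may assume that a subsequence converges uniformly, almost surely, to a pair $(X,W)$. Independence of increments passes to the limit, so $W$ is a Brownian motion for the filtration generated by $(X,W)$.

For almost every $t$, the drifts are bounded uniformly in $k$ on a neighbourhood of $t$. Girsanov's theorem then gives $P(X_t^k\in O)\le C_t|O|^{1/2}$ for open sets $O$. Hence $X_t$ has a density.

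The field $b(t,\cdot)$ is continuous almost everywhere. So for almost every $t$, $b_k^\pm(t,X_t^k)\to b(t,X_t)$ almost surely. By dominated convergence, $X$ is a weak solution with drift $b$. Call its law $P^\pm$.

Let $\pi=P(|x+\sigma W_1|\le1)>0$. Both laws give the event $\{|X_1|\le1\}$ probability $\pi$. The voting property and the portmanteau theorem give

$$P^\pm\big(|X_1|\le1,\ \pm X_2\cdot e_1\ge\tfrac12\big)\ge0.9\,\pi .$$

The two events are disjoint, so $P^+\ne P^-$. This completes the proof of Theorem 3. ∎

### 6.4 Why Theorem 1 must be an a priori estimate

Keep the drifts of Section 6.3, extended by zero to all times. Take a smooth $\phi$ with $|\phi|\le1$ and $\phi(x)=\pm1$ for $\pm x\cdot e_1\ge1/2$. Let $u_k^\pm(s,x)$ be the expectation of $\phi(X_2)$ for the drift $b_k^\pm$, started from $(s,x)$.

By Theorem 1, subsequences converge locally uniformly to functions $u^\pm$. Caccioppoli's inequality bounds the gradients in $L^2_{\rm loc}$, and $b_k^\pm\to b$ in $L^2$. So $w=u^+-u^-$ is a bounded continuous weak solution of the backward equation with drift $b$.

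This solution vanishes during the last gate, and we extend it by zero to later times. On the other hand, $w(1,\cdot)\ge8/5$ on $B_1$.

Let $S=\sup w>0$. Since $b=0$ before time $1$, this is also the supremum over $[1,2]\times\mathbb R^d$. Harnack's inequality for $S-w$, in reversed time, would give $S-w\ge cS$ on that whole strip. This contradicts the definition of $S$.
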